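\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\VV}{\mathbb V}
\newcommand{\XX}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\D}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\bw}{\mathbf w}
\newcommand{\bff}{\mathbf f}
\newcommand{\bl}{\mathbf l}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ass}[theo]{Assumption}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title[The shoreline problem in two dimensions]{The shoreline problem for the two-dimensional Green--Naghdi equations}
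\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Green--Naghdi equations describe dispersive waves in shallow water. When the depth vanishes along a moving shoreline they form a degenerate free boundary problem, which Lannes and M\'etivier solved locally in time in one horizontal dimension, for small contact angles and under a sign condition imposed throughout the fluid. We prove local existence and uniqueness in every dimension, for curved shorelines and general topography, uniformly in the shallowness parameter $\mu\in[0,1]$. The sign condition is needed only on the shoreline. The contact angle is arbitrary if the data satisfy compatibility conditions which are necessary for a smooth solution to exist. For small angles all sufficiently smooth data are compatible, and the solution is within $O(\mu)$ of the shallow water solution. For large angles some restriction on the data is unavoidable: at every angle above $\arctan\sqrt{12/5}$ there are smooth data with no classical solution of bounded velocity gradient.
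\end{abstract}

\maketitle

\section{Introduction}

\subsection{Presentation of the problem}

Consider a layer of water of depth $H$ and vertically averaged velocity $U\in\RR^d$, above a bottom of elevation $B$. The physical horizontal dimensions are $d=1,2$. In dimensionless variables, with $D_t=\D_t+U\cdot\nabla$, the nonlinear shallow water equations are
\begin{equation}\label{SW}
D_tH+H\dv U=0,\qquad D_tU+\nabla(H+B)=0 .
\end{equation}
Let $\mu$ be the squared ratio of the typical depth to the typical wavelength. Keeping the $O(\mu)$ corrections to the hydrostatic pressure leads to the Green--Naghdi equations (see \cite{La20}),
\begin{equation}\label{GN}
D_tH+H\dv U=0,\qquad D_tU+\frac1H\nabla(H^2P)+Q\nabla B=0,
\end{equation}
where
$$
P=\tfrac12+\mu\big(\tfrac12D_t^2B+\tfrac13D_t^2H\big),\qquad
Q=1+\mu\big(D_t^2B+\tfrac12D_t^2H\big).
$$
In the shoreline problem, \eqref{GN} is posed on the unknown wet region $\Omega_t=\{H(t,\cdot)>0\}$. Its boundary moves with velocity $U$, and $H$ vanishes there with a nonzero gradient. The slope of the depth in physical variables is $\sqrt\mu|\nabla H|$. Over a flat bottom this is the tangent of the contact angle.

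When the depth has a positive lower bound, the Cauchy problem for \eqref{GN} is well understood; see for instance \cite{AL08,DI18}. When $\mu=0$ and $B=0$, the shoreline problem is the physical vacuum problem of gas dynamics, solved in several dimensions in \cite{CS12,JM15} and at low regularity in \cite{IT24}. For the Euler equations with an emerging bottom, a priori estimates at small angles are given in \cite{dP19}, and existence results with surface tension, in one horizontal dimension, in \cite{MW21,HLW26}.

For \eqref{GN} with $\mu>0$ and a shoreline, the only existence theorem we know of is that of Lannes and M\'etivier \cite{LM18}. They take $d=1$ and an initial velocity in $H^{16}$, and obtain a solution on a time interval independent of $\mu\in[0,1]$ under two conditions at $t=0$. The slope $\sqrt\mu\,\D_XH$ must be small at the shore, and $1+\mu D_t^2B$ must have a positive lower bound in the whole fluid.

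Their proof uses the dimension in an essential way. For $d=1$ the mass equation gives the whole gradient of the velocity, whereas for $d=2$ the mass equation and the energy only give its divergence. In gas dynamics the missing derivatives come from the vorticity equation. For \eqref{GN}, the transported vorticity contains derivatives of $\dv U$, and this argument does not close in the same way.

Our results are stated precisely in Theorems \ref{main}, \ref{small} and \ref{large}. They can be summarized as follows.

\begin{theo*}
Let $d\ge1$ and $\mu\in[0,1]$, and let the initial depth vanish with nonzero slope along a smooth shoreline.

{\bf i.} Suppose that the data satisfy finitely many compatibility conditions, and that $1+\mu D_t^2B$ has a positive lower bound on the initial shoreline. Then, whatever the contact angle, the shoreline problem has a unique regular solution on a time interval independent of $\mu$.

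{\bf ii.} If $\sqrt\mu|\nabla H|$ is small on the initial shoreline, all sufficiently smooth data are compatible, and this solution differs from that of \eqref{SW} by $O(\mu)$.

{\bf iii.} Over a flat bottom, for every contact angle larger than $\arctan\sqrt{12/5}\approx57.2^\circ$, there are smooth data at rest for which no classical solution has a bounded velocity gradient.
\end{theo*}

One would like well-posedness for all smooth data satisfying the sign condition, with no restriction on the angle. Part iii shows that this is false, already in the setting of \cite{LM18}. Two points are not settled here. We do not determine the largest angle up to which all smooth data have a solution. We also do not optimize the number of derivatives, which is far larger than $16$, so the quantitative form of the one-dimensional theorem of \cite{LM18} is not superseded.

The proof rests on a symmetric form of the linearized equations, which we invert with a fixed loss of derivatives in spaces where one normal derivative costs five conormal ones. Several of its ingredients come from earlier work. The compact formulation of \S\ref{sectcompact} expresses the variational structure found by Miles and Salmon \cite{MS85}. Writing the perturbation in the Lagrangian frame, and commuting with Lie derivatives that respect the divergence, are ideas of Lindblad \cite{Li05}. Spaces in which a normal derivative counts twice are classical for characteristic hyperbolic problems \cite{Al89,Se96}. The iteration is Moser's \cite{Mo61}; Nash--Moser schemes were applied to other physical vacuum problems in \cite{Ma16,Zh26}. The weighted energy, and the link between the contact angle and a regular singular point of the dispersive operator, are those of \cite{LM18}.

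\subsection{Outline of the paper}

Section \ref{sectreform} fixes the free boundary. Section \ref{sectlin} computes the linearized operator and proves its energy estimate. Section \ref{sectmain} states the results and deduces the main theorem from three technical statements, which are proved in Sections \ref{secttech} and \ref{sectexist}. Section \ref{sectinit} shows that smooth data are compatible when the angle is small. Section \ref{sectlarge} proves nonexistence for large angles.

\section{Reformulation of the problem}\label{sectreform}

\subsection{The initial domain}\label{sectdomain}

We write $C_b^\infty$ for the smooth functions that are bounded together with all their derivatives, and $H^\infty=\bigcap_kH^k$. The following assumption is in force throughout.

\begin{ass}\label{ass}
One has $h_0\in C_b^\infty(\RR^d)$, $\nabla B\in C_b^\infty(\RR^d)$ and $\mu\in[0,1]$. The initial wet region is $\Omega=\{h_0>0\}$, the initial depth is $h_0|_\Omega$, and
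$$
\inf_\Omega\,(h_0+|\nabla h_0|)>0,\qquad \nabla(h_0+B)\in H^\infty(\Omega).
$$
\end{ass}

This covers lakes, seas around islands, unbounded coasts and the half-line. Let $\Gamma=\D\Omega$. Near each point of $\Gamma$, the function $z=h_0$ and $d-1$ suitable Cartesian coordinates $y$ form a chart onto a cube of fixed size centered at the origin, with uniform bounds on all derivatives. We fix a family of such \emph{boundary charts}, with bounded overlap, covering a set $\{0\le h_0\le z_0\}\cap\overline\Omega$. We also fix a uniformly smooth partition of unity subordinate to these charts and to $\{h_0>z_0/2\}$. The usual Sobolev embeddings hold in $\Omega$, and $C^1_b(\overline\Omega)$ embeds in the Lipschitz functions.

\smallskip\noindent
{\bf N.B.} Constants may depend on $d$, $h_0$ and $B$. Except in Section \ref{sectlarge}, they do not depend on $\mu\in[0,1]$ or on $T\in(0,1]$.

\subsection{The equations in Lagrangian coordinates}

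Let $\vp(t,x)$, $x\in\Omega$, be the flow of $U$. Dots denote time derivatives and $D$ denotes the Jacobian matrix in $x$. Set
$$
J=\det D\vp,\qquad h=h_0/J,\qquad b=B(\vp).
$$
The mass equation says that $H\circ\vp=h$. Hence, in these coordinates,
$$
P=\tfrac12+\mu\big(\tfrac12\ddot b+\tfrac13\ddot h\big),\qquad Q=1+\mu\big(\ddot b+\tfrac12\ddot h\big),
$$
and the shoreline problem with initial velocity $u_0$ becomes
\begin{equation}\label{Lag}
\begin{gathered}
\cF(\vp):=\ddot\vp+Q\,(\nabla B)(\vp)+D\vp^{-T}\big(h\nabla P+2P\nabla h\big)=0,\\
\vp|_{t=0}=x,\qquad \dot\vp|_{t=0}=u_0 .
\end{gathered}
\end{equation}
No boundary condition is imposed. Conversely, if $\vp$ solves \eqref{Lag} and each $\vp(t,\cdot)$ is a diffeomorphism onto its image $\Omega_t$, then $H=h\circ\vp^{-1}$ and $U=\dot\vp\circ\vp^{-1}$ solve the shoreline problem. The operator $\cF$ has order two in time and order two in space, and $\cF(x)=\nabla(h_0+B)$.

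\subsection{A compact formulation}\label{sectcompact}

Define two vectors of $\RR^{d+2}$ and a scalar by
$$
\Phi=\Big(\vp,\ \sqrt\mu\,\big(b+\tfrac h2\big),\ \sqrt{\tfrac\mu{12}}\,h\Big),\qquad
e=\Big(0,\ \tfrac12,\ \tfrac1{\sqrt{12}}\Big),\qquad \pi=b+\tfrac h2+hP .
$$
Since $D\Phi^T\ddot\Phi=D\vp^T\ddot\vp+(Q-1)\nabla b+(P-\frac12)\nabla h$, we have
\begin{equation}\label{compact}
D\vp^T\cF(\vp)=D\Phi^T\ddot\Phi+\nabla\pi,\qquad P=\tfrac12+\sqrt\mu\,e\cdot\ddot\Phi .
\end{equation}

\section{Linearization of the equations}\label{sectlin}

Fix $\delta\in(0,1]$. A map $\vp$ with $\vp-x\in C^\infty([0,T];H^\infty(\Omega))$ is called \emph{admissible} if
\begin{equation}\label{adm}
|D\vp-I|\le\tfrac12\ \text{ in }[0,T]\times\Omega,\qquad 2P\ge\tfrac\delta2\ \text{ on }[0,T]\times\Gamma .
\end{equation}
It need not be a solution. In this section $\vp$ is admissible, and constants depend on $\delta$ and on a bound for $\vp-x$ in $C^6_b([0,T]\times\Omega)$.

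\subsection{The linearized operator}

To a vector field $w$ on $\Omega$ we associate
$$
\theta_w=\dv(h_0w),\qquad \bw=(w,\sqrt\mu\,\theta_w)\in\RR^{d+1}.
$$

\begin{lem}\label{lemlin}
There are a function $a$ and an operator $\cA=A_2\D_t^2+A_1\D_t+A_0$, with $(d+1)\times(d+1)$ matrix coefficients, such that for every $w$,
\begin{equation}\label{lin}
D\vp^T\cF'(\vp)[D\vp\,w]=R-\nabla\big(a\theta_w+\sqrt\mu\,h_0\rho\big),\quad\text{where }(R,\rho)=\cA\bw .
\end{equation}
The matrix $A_2$ is symmetric, and $A_2\ge cI$, $a\ge c$ for some $c>0$. The $A_i$ and $a$ are smooth functions of $x$ and of the derivatives of $\vp-x$ of order at most $5$, with bounds uniform in $\mu$.
\end{lem}

\begin{proof}
Let a prime denote the variation in the direction $\xi=D\vp\,w$, and write $\theta=\theta_w$. Then $b'=w\cdot\nabla b$ and $J'=\dv(Jw)$, so that $h'=w\cdot\nabla h-\theta/J$. It follows that
$$
Y:=\Phi'=D\Phi\,w-\sqrt\mu\,\frac\theta J\,e=K\bw,\qquad K:=\big(D\Phi\ \big|\ {-e/J}\big),
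$$
and that
$$
\pi'=w\cdot\nabla\pi-\big(P+\tfrac12\big)\frac\theta J+\sqrt\mu\,h\,e\cdot(\ddot Y-D\ddot\Phi\,w).
$$
Take the variation of \eqref{compact}, and use
$$
D\xi^T\cF=\nabla(\xi\cdot\cF)-D\cF^T\xi,\qquad DY^T\ddot\Phi=\nabla(Y\cdot\ddot\Phi)-D\ddot\Phi^TY,
$$
where $\cF$ stands for the function $\cF(\vp)$. This gives
$$
D\vp^T\cF'(\vp)\xi=D\Phi^T\ddot Y-D\ddot\Phi^TY+D\cF^T\xi+\nabla\big(\pi'+Y\cdot\ddot\Phi-\xi\cdot\cF\big).
$$
By \eqref{compact} again, $Y\cdot\ddot\Phi-\xi\cdot\cF=-w\cdot\nabla\pi-(P-\frac12)\theta/J$. The two terms $w\cdot\nabla\pi$ cancel. Thus \eqref{lin} holds, for any constant $\kappa$, with
\begin{gather*}
a=2P/J+\kappa\mu h_0,\qquad R=D\Phi^T\ddot Y-D\ddot\Phi^TY+D\cF^TD\vp\,w,\\
\rho=-J^{-1}e\cdot(\ddot Y-D\ddot\Phi\,w)-\kappa\sqrt\mu\,\theta .
\end{gather*}
In particular $A_2=K^TK$. The first $d$ components of $K\bw$ are $D\vp\,w$. They control $w$, and the last component then controls $\sqrt\mu\,\theta$. Hence $A_2\ge cI$.

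It remains to choose $\kappa$. We have $|2P-1|+|\nabla P|\le C\mu$. In a boundary chart, integration in $z$ from $\Gamma$ gives $2P\ge\delta/2-C\mu h_0$. Where $h_0\ge z_0$, we have $2P\ge1-C\mu h_0/z_0$. So $a\ge c$ for a large $\kappa$ independent of $\mu$.
\end{proof}

\begin{rem}
The term $\kappa\mu h_0$ added to $a$ is compensated by a term of order zero in $\cA$. This is why no sign condition is needed away from the shoreline.
\end{rem}

\subsection{Linear estimates}

Let $L^2_1=L^2(\Omega,h_0\,dx)$, and let $\VV$ be the Hilbert space of the vector fields $w\in L^2_1$ with $\theta_w\in L^2(\Omega)$. For a space $E$, let $C^\infty_\flat(E)$ be the space of smooth maps $[0,T]\to E$ that vanish to infinite order at $t=0$. Given $\bff\in C^\infty_\flat(L^2_1)$ and $g\in C^\infty_\flat(L^2)$, consider the problem
\begin{equation}\label{weak}
(\cA\bw-\bff,\mathbf v)_{L^2_1}+(a\theta_w-g,\theta_v)_{L^2}=0\qquad\text{for all }v\in\VV .
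\end{equation}
When $\bff=(f,0)$ and $g=0$, it implies, in the sense of distributions,
\begin{equation}\label{strong}
R-f=\nabla\big(a\theta_w+\sqrt\mu\,h_0\rho\big),\qquad (R,\rho)=\cA\bw .
\end{equation}
The energy norm is $\cE(w)=\|\bw\|_{L^2_1}+\|\dot\bw\|_{L^2_1}+\|\theta_w\|_{L^2}$.

\begin{prop}\label{energy}
If $w\in C^\infty_\flat(\VV)$ solves \eqref{weak}, then
\begin{equation}\label{EE}
\cE(w)(t)^2\le C\int_0^t\big(\|\bff\|_{L^2_1}^2+\|\dot g\|_{L^2}^2\big)\,dt' .
\end{equation}
The same holds for solutions $w\in C^\infty_\flat(H^\infty)$ of \eqref{strong}, with $\bff=(f,0)$ and $g=0$.
\end{prop}

\begin{proof}
Take $v=\dot w$ in \eqref{weak}. In the second case, multiply \eqref{strong} by $h_0\dot w$ and integrate by parts; there is no boundary term because $h_0=0$ on $\Gamma$. We get
\begin{multline*}
\frac d{dt}\Big[\tfrac12(A_2\dot\bw,\dot\bw)_{L^2_1}+\tfrac12\|\bw\|^2_{L^2_1}+\tfrac12(a\theta_w,\theta_w)_{L^2}-(g,\theta_w)_{L^2}\Big]\\
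\le C\big(\cE(w)^2+\|\bff\|_{L^2_1}^2+\|\dot g\|_{L^2}^2\big).
\end{multline*}
Integrate in time, use $\|g(t)\|_{L^2}^2\le\int_0^t\|\dot g\|_{L^2}^2$, and apply Gronwall's lemma.
\end{proof}

\section{Main result}\label{sectmain}

\subsection{Notations}\label{sectnot}

The results are stated in the spaces $\XX^k_T=C^k([0,T];H^k(\Omega))$. The proofs use an anisotropic scale. Let
$$
\nu=\frac{\nabla h_0}{h_0+|\nabla h_0|^2},\qquad Z_0=\D_t,\qquad Z_i=\D_i-(\D_ih_0)\,\nu\cdot\nabla\quad(1\le i\le d).
$$
Then $Z_ih_0=\nu_ih_0$, so the $Z_i$ are tangent to $\Gamma$. Any field with $X\cdot\nabla h_0=mh_0$ satisfies $X\cdot\nabla=\sum_i(X_i+m\D_ih_0)Z_i$. Hence the $Z_i$ generate, over $C_b^\infty$, all the fields tangent to $\Gamma$, among them the $h_0\D_j$. We call $Z_0,\dots,Z_d$ \emph{conormal} derivatives.

A \emph{word} $W$ is a product, in any order, of letters $Z_0,\dots,Z_d$ and $\D_1,\dots,\D_d$. Its \emph{weight} $|W|$ counts $1$ for each $Z_i$ and $5$ for each $\D_j$. We set
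$$
\EE_T=C^\infty_\flat(H^\infty(\Omega)),\qquad \|f\|_s=\sum_{|W|\le5s}\|Wf\|_{L^2(0,T;L^2_1)}\quad(s=0,1,2,\dots).
$$
Since $[Z_i,\D_j]$ is a combination of the $\D_l$, the letters $\D_j$ of a word can be moved to its right end without increasing their number or the weight. In a boundary chart we may equivalently use $\D_t$, $\D_y$ and $\Theta=z\D_z$ with weight $1$, and $\D_z$ with weight $5$.

Hardy's inequality $\int_0^\infty f^2dz\le4\int_0^\infty z^2(\D_zf)^2dz$, valid when $f$ vanishes for large $z$, gives
\begin{equation}\label{hardy}
\|f\|_{L^2(\Omega)}\le C\big(\|f\|_{L^2_1}+\|\nabla f\|_{L^2_1}\big).
\end{equation}
With Sobolev's embedding and one integration in time, it follows that for $f\in\EE_T$,
\begin{equation}\label{embed}
\|f\|_{L^\infty}\le C\|f\|_{d+2},\qquad \|f\|_{\XX^k_T}\le C\|f\|_{2k+2},\qquad \|f\|_s\le C\|f\|_{\XX^{5s}_T}.
\end{equation}
We fix $r=d+9$.

\subsection{Statement of the results}

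Let $\vp_j=\D_t^j\vp|_{t=0}$, so that $\vp_0=x$ and $\vp_1=u_0$. Since $\cF$ is affine in $\ddot\vp$,
\begin{equation}\label{recur}
\D_t^j\cF(\vp)|_{t=0}=\mathbf d\,\vp_{j+2}+F_j(\vp_1,\dots,\vp_{j+1}).
\end{equation}
Here the $F_j$ are nonlinear differential operators of order at most two in $x$. The linear operator $\mathbf d$ is computed in \eqref{defd} and is injective on $H^2(\Omega)$. The data therefore determine the $\vp_j$, as long as these exist and are regular up to $\Gamma$.

\begin{defi}
Let $N\ge d+2$. The data are \emph{compatible at order $N$} if $\vp_1=u_0\in H^N(\Omega)$ and there are $\vp_2,\dots,\vp_N\in H^N(\Omega)$ for which \eqref{recur} vanishes for $0\le j\le N-2$. We then set $\mathfrak m_N=\sum_{j=1}^N\|\vp_j\|_{H^N}$.
\end{defi}

Compatibility at order $N$ is necessary for the existence of a solution with $\vp-x\in\XX^N_T$. On $\Gamma$ we have $h=0$, hence $2P=Q=1+\mu\ddot b$. The initial value of this quantity is the Taylor coefficient
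$$
\mathfrak a=1+\mu\big(\nabla B\cdot\vp_2+\nabla^2B(u_0,u_0)\big).
$$
On $\Gamma$, equation \eqref{Lag} gives $\vp_2=-\mathfrak a\nabla(h_0+B)$. Therefore, for compatible data,
\begin{equation}\label{taylor}
\big(1+\mu\nabla B\cdot\nabla(h_0+B)\big)\,\mathfrak a=1+\mu\nabla^2B(u_0,u_0)\qquad\text{on }\Gamma .
\end{equation}

\begin{theo}\label{main}
There are integers $k_0$ and $N(k_0)\le N(k_0+1)\le\dots$, depending only on $d$, with the following property. Under Assumption \ref{ass}, suppose that the data are compatible at order $N_0=N(k_0)$, that $\mathfrak m_{N_0}\le M$, and that $\mathfrak a\ge\delta>0$ on $\Gamma$.

Then there is $T=T(M,\delta)>0$, independent of $\mu$, such that \eqref{Lag} has a unique solution with $\vp-x\in\XX^{k_0}_T$. Each $\vp(t,\cdot)$ is a diffeomorphism of $\overline\Omega$ onto its image.

If the data are compatible at order $N(k)$, then $\vp-x$ is bounded in $\XX^k_T$, with the same $T$, in terms of $M$, $\delta$ and $\mathfrak m_{N(k)}$. In particular, $\vp-x\in C^\infty([0,T];H^\infty)$ if and only if the data are compatible at every order.
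\end{theo}

For small angles, all the hypotheses become explicit.

\begin{theo}\label{small}
For each $k\ge k_0$ there are an integer $n$ and $\eps>0$, depending only on $k$ and $d$, with the following property. Under Assumption \ref{ass}, let $u_0\in H^n(\Omega)$ and suppose that
\begin{equation}\label{condsmall}
\sqrt\mu\,|\nabla h_0|\le\eps\quad\text{and}\quad 1+\mu\nabla^2B(u_0,u_0)\ge\delta>0\qquad\text{on }\Gamma .
\end{equation}
Then \eqref{Lag} has a unique solution $\vp^\mu\in x+\XX^k_T$, and
$$
\|\vp^\mu-x\|_{\XX^k_T}\le C,\qquad \|\vp^\mu-\vp^0\|_{\XX^k_T}\le C\mu,
$$
where $\vp^0$ is the shallow water solution with the same data. The constants $T>0$ and $C$ depend on $k$, $\delta$ and $\|u_0\|_{H^n}$, and not on $\mu$.
\end{theo}

For given $h_0$ and $u_0$, condition \eqref{condsmall} holds for all small $\mu$. Its second part always holds when the bottom is plane or convex near the shoreline. Its first part cannot be dropped.

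\begin{theo}\label{large}
Let $B=0$, $u_0=0$, $\alpha>0$ and $\mu\alpha^2>12/5$. Consider either of the initial depths
\begin{itemize}
\item[(a)] $h_0=\frac\alpha2(1-|x|^2)$ on the unit ball $\Omega$ of $\RR^d$, $d\ge1$;
\item[(b)] $h_0=\alpha(1-e^{-x})$ on $\Omega=(0,\infty)$.
\end{itemize}
Then for no $T>0$ does \eqref{Lag} have a solution $\vp\in C^4([0,T]\times\Omega)$ with $D\dot\vp$ bounded.
\end{theo}

In this statement $\Omega$ is open, so the bound on $D\dot\vp$ is the only assumption at the shoreline. It holds whenever $\nabla U$ is bounded.

\subsection{Higher order estimates}

The next three statements are proved in Sections \ref{secttech} and \ref{sectexist}.

\begin{prop}\label{smoothing}
There are linear operators $S_\lambda:\EE_T\to\EE_T$, $\lambda\ge1$, such that for $s\le s'$,
$$
\|S_\lambda f\|_{s'}\le C_{s'}\lambda^{s'-s}\|f\|_s,\qquad \|f-S_\lambda f\|_s\le C_{s'}\lambda^{s-s'}\|f\|_{s'} .
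$$
Consequently, if $s=(1-\tau)s_1+\tau s_2$ with $0\le\tau\le1$,
\begin{equation}\label{interp}
\|f\|_s\le C\|f\|_{s_1}^{1-\tau}\|f\|_{s_2}^{\tau}.
\end{equation}
\end{prop}

In the two other statements, $\vp^a$ and $\vp=\vp^a+\psi$ are admissible, with $\psi\in\EE_T$ and $\|\psi\|_r\le1$. The constants $C_s$ depend on $s$, on $\delta$, and on $L^\infty$ bounds for the derivatives of $\vp^a-x$ up to an order determined by $s$ and $d$.

\begin{lem}\label{nonlin}
One has $\|\cF(\vp)-\cF(\vp^a)\|_s\le C_s(1+\|\psi\|_{s+r})$. If moreover $\xi\in\EE_T$, $\vp+\xi$ is admissible and $\|\psi\|_{s+r}+\|\xi\|_{s+r}\le M$, then
\begin{gather*}
\|\cF'(\vp)\xi\|_{s+2}\le C_s(M)\|\xi\|_{s+r},\\
\|\cF(\vp+\xi)-\cF(\vp)-\cF'(\vp)\xi\|_{s+2}\le C_s(M)\|\xi\|_{s+r}^2 .
\end{gather*}
\end{lem}

\begin{prop}\label{tame}
The operator $\cF'(\vp)$ is a bijection of $\EE_T$. If $\cF'(\vp)\xi=G$, then for all $s\ge0$,
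$$
\|\xi\|_s\le C_s\big(\|G\|_{s+2}+\|\psi\|_{s+r}\|G\|_2\big).
$$
\end{prop}

\subsection{The iterative scheme}

Let $\vp^a$ be admissible with a margin, in the sense that
\begin{equation}\label{margin}
|D\vp^a-I|\le\tfrac14\ \text{ in }[0,T]\times\Omega,\qquad 2P[\vp^a]\ge\tfrac{3\delta}4\ \text{ on }[0,T]\times\Gamma .
\end{equation}
By \eqref{embed} there is $\eta_0\in(0,1]$ such that, whenever $\|\psi\|_r\le\eta_0$, the map $\vp^a+\psi$ satisfies these inequalities with $\frac13$ and $\frac{2\delta}3$. Set $q=r+2$.

\begin{prop}\label{moser}
Let $0<\eta\le\eta_0$ and $M>0$. There is $\eps_0>0$, depending only on $\eta$, $\delta$, $M$ and bounds for a fixed number of derivatives of $\vp^a-x$, with the following property. If $f\in\EE_T$, $\|f\|_{14q+2}\le M$ and $\|f\|_2\le\eps_0$, there is $\psi\in\EE_T$ such that
$$
\cF(\vp^a+\psi)-\cF(\vp^a)=f,\qquad \|\psi\|_r\le\eta .
$$
Each $\|\psi\|_s$ is bounded in terms of $\delta$, $\|f\|_{2s+2}$ and the derivatives of $\vp^a-x$ up to an order determined by $s$ and $d$.
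\end{prop}

\begin{proof}
Let $\lambda_0\ge2$, $\lambda_{n+1}=\lambda_n^{3/2}$ and $\psi_0=0$. Define
\begin{gather*}
G_n=\cF(\vp^a+\psi_n)-\cF(\vp^a)-f,\\
\xi_n=-\cF'(\vp^a+\psi_n)^{-1}G_n,\qquad \psi_{n+1}=\psi_n+S_{\lambda_n}\xi_n .
\end{gather*}
We take $\eps_0=\lambda_0^{-6q}$ and show by induction, for $\lambda_0$ large, that
\begin{equation}\label{induc}
\|\psi_n\|_r\le\eta,\qquad \|G_n\|_2\le\lambda_n^{-6q}.
\end{equation}
Suppose that this holds up to rank $n$. Proposition \ref{tame} and Lemma \ref{nonlin} give
$$
\|\xi_n\|_0\le C\lambda_n^{-6q},\qquad \|\xi_n\|_s\le C_s(1+\|\psi_n\|_{s+q}),
$$
where $C_s$ now also depends on $\|f\|_{s+2}$. The same bounds hold at the earlier ranks. By Proposition \ref{smoothing}, the numbers $\beta_j=\lambda_j^{-3q}(1+\|\psi_j\|_{s+q})$ therefore satisfy $\beta_{j+1}\le C_s\lambda_j^{-q/2}\beta_j$ for $j\le n$. The product $\prod_j\max(1,C_s\lambda_j^{-q/2})$ is bounded independently of $\lambda_0\ge2$. Hence
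\begin{equation}\label{high}
\|\xi_n\|_s\le C_s\lambda_n^{3q}\quad\text{for all }s,
\end{equation}
with $C_s$ independent of $n$ and $\lambda_0$.

Next, $\|S_{\lambda_j}\xi_j\|_r\le C\lambda_j^{-5q}$ for $j\le n$, so that $\|\psi_{n+1}\|_r\le\eta$ if $\lambda_0$ is large. The new residual $G_{n+1}$ is the sum of $\cF'(\vp^a+\psi_n)(S_{\lambda_n}-1)\xi_n$ and a Taylor remainder. Lemma \ref{nonlin} with $s=0$ and \eqref{high} with $s=14q$ give
$$
\|G_{n+1}\|_2\le C\lambda_n^{r-14q}\lambda_n^{3q}+C\lambda_n^{-10q}\le C\lambda_n^{-10q}.
$$
For $\lambda_0$ large this is at most $\lambda_n^{-9q}=\lambda_{n+1}^{-6q}$, which proves \eqref{induc}.

Finally, \eqref{interp} gives $\|S_{\lambda_n}\xi_n\|_s\le C_s\|\xi_n\|_0^{1/2}\|\xi_n\|_{2s}^{1/2}\le C_s\lambda_n^{-3q/2}$. So $\psi_n$ converges in every norm $\|\cdot\|_s$, and its limit has the stated properties.
\end{proof}

\begin{rem}
Nontrivial smooth solutions exist on arbitrarily steep shores. Let $d=2$ and let $h_0+B$ be constant on $\Omega$, so that $\vp^a=x$ is a state of rest. Apply the proposition with $T=1$ and $f=\sigma f_0$, where $f_0\in\EE_1$ vanishes for $t\ge\frac12$ and $\sigma$ is small. The resulting $\vp$ is smooth, tends to $x$ as $\sigma\to0$, and solves $\cF(\vp)=0$ for $t\ge\frac12$. By \eqref{compact},
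$$
\D_t\curl(D\Phi^T\dot\Phi)=\curl(D\vp^Tf).
$$
For $t\ge\frac12$ the conserved vorticity $\curl(D\Phi^T\dot\Phi)$ is thus $\sigma\curl\int_0^1f_0\,dt+o(\sigma)$, where $f_0$ is at our disposal.
\end{rem}

\subsection{Construction of the solution}\label{sectconstr}

We prove the existence and regularity statements of Theorem \ref{main}. We may assume $\delta\le1$. Let the data be compatible at order $N\ge N_0$, and set
$$
\vp^a=x+\sum_{1\le j\le N_0}\frac{t^j}{j!}\vp_j+\chi\Big(\frac t\tau\Big)\sum_{N_0<j\le N}\frac{t^j}{j!}\vp_j .
$$
Here $\chi\in C_c^\infty(\RR)$ equals $1$ near $0$, and $\tau$ is chosen, in terms of $N$ and $\mathfrak m_N$, so that the last term has norm at most $1$ in $\XX_1^{N_0}$. Then $\vp^a-x$ is bounded in $\XX^{N_0}_1$ in terms of $M$ alone. Since $2P[\vp^a]=\mathfrak a\ge\delta$ on $\{0\}\times\Gamma$, the inequalities \eqref{margin} hold with $\frac18$ and $\frac{7\delta}8$ on an interval $[0,T_0]$ depending only on $M$ and $\delta$.

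The function $f=-\cF(\vp^a)$ belongs to $\XX^{N-2}_{T_0}$, and $\D_t^jf|_{t=0}=0$ for $j\le N-2$. Extending it by zero for $t<0$, delaying it and mollifying it, we approximate it in $\XX^{N-2}_{T_0}$ by functions $f_m\in\EE_{T_0}$. Approximating the $\vp_j$ in $H^N$ by elements of $H^\infty$ gives maps $\vp^a_m$ that satisfy \eqref{margin}.

If $N_0$ is large enough in terms of $d$, then for large $m$ all the quantities on which $\eps_0$ depends in Proposition \ref{moser} are controlled by $\eta$, $M$ and $\delta$. Moreover $\|f_m\|_2\le C(M)\sqrt T$ on $[0,T]$. So there is $T=T(M,\delta)$ for which the proposition provides $\psi_m\in\EE_T$ with
$$
\cF(\vp^a_m+\psi_m)=\cF(\vp^a_m)+f_m .
$$
The right-hand side tends to $0$. Given $k\ge4$, if $N$ is at least some $N(k)$, then $(\psi_m)$ is bounded in $\XX^{k+d+1}_T$ in terms of $M$, $\delta$ and $\mathfrak m_N$. A subsequence converges locally in $C^4$ to some $\psi\in\XX^k_T$, and $\vp=\vp^a+\psi$ solves \eqref{Lag}.

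We take $\eta$ and $T_0$ so small that $\vp(t,\cdot)-x$ has Lipschitz constant at most $\frac12$. Then $\vp(t,\cdot)$ is a diffeomorphism onto its image. The uniqueness proved next shows that $\vp$ does not depend on $N$.

\subsection{Stability and end of the proof of Theorem \ref{main}}

\begin{prop}\label{stab}
For each $k\ge0$ there is $k'\ge\max(k,d+4)$, depending only on $k$ and $d$, with the following property. Let $\vp$ be a solution constructed in \S\ref{sectconstr}. Let $\tilde\vp$ be any solution of \eqref{Lag} on $[0,T]$ with the same $h_0$ and $B$, any initial velocity, and a parameter $\tilde\mu\in[0,1]$. If $\vp-x$ and $\tilde\vp-x$ have norm at most $M'$ in $\XX^{k'}_T$, then
$$
\|\tilde\vp-\vp\|_{\XX^k_T}\le C(M',\delta)\,\Delta,\qquad
\Delta:=|\tilde\mu-\mu|+\sum_{j=1}^{k'}\|\tilde\vp_j-\vp_j\|_{H^{k'}} .
$$
\end{prop}

\begin{proof}
We may assume that $\Delta$ is small. Let $\xi^a$ be the Taylor polynomial of degree $k'$ of $\tilde\vp-\vp$ at $t=0$, and let $\xi=\tilde\vp-\vp-\xi^a$. In $\XX^{k'}_T$, the function $\xi$ is a limit of elements of $\EE_T$, and $\vp$ is a limit of admissible maps. For $k'$ large, the estimates used below therefore extend to them by continuity.

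Let $s=\max(r,2k+2)$, and let $y(t)$ be the norm $\|\xi\|_s$ computed on $[0,t]$. As long as $y(t)$ is small, $\vp+\xi$ satisfies \eqref{adm} on $[0,t]$. Since $\vp+\xi=\tilde\vp-\xi^a$ and $\cF$ is affine in $\mu$, we have there $\|\cF(\vp+\xi)\|_{s+2}\le C\Delta$. Apply Proposition \ref{tame} and Lemma \ref{nonlin} with $\vp^a=\vp$ and $\psi=0$. As $\cF(\vp)=0$,
$$
y\le C\|\cF'(\vp)\xi\|_{s+2}\le C\Delta+C\|\xi\|_{s+r}^2\le C\Delta+Cy^{3/2}.
$$
The last step uses \eqref{interp} between $s$ and $s+4r$. The function $y$ is continuous and $y(0)=0$, so $y\le2C\Delta$ on $[0,T]$. We conclude with \eqref{embed}.
\end{proof}

Let $k_0$ be the integer $k'$ corresponding to $k=0$. Two solutions in $x+\XX^{k_0}_T$ with the same data have the same $\vp_j$ for $j\le k_0$, by \eqref{recur} and the injectivity of $\mathbf d$. Then $\Delta=0$, and uniqueness follows. This completes the proof of Theorem \ref{main}.

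\section{Technical details for the proof of Theorem \ref{main}}\label{secttech}

\subsection{Proof of Proposition \ref{smoothing}}

Choose a Schwartz function $\omega$ supported in $[0,\infty)$, with $\int\omega=1$ and $\int\sigma^n\omega\,d\sigma=0$ for all $n\ge1$. One obtains it by multiplicative mollification of the function in \cite[Ch.~VI, \S3.2, Lemma~1]{St70}. Functions in $\EE_T$ are extended by zero for $t<0$.

We first work on the half-space $z>0$, with the measure $z\,dt\,dy\,dz$. The commuting operators $(\mathsf D_0,\dots,\mathsf D_d)=(\D_t,\D_y,\Theta+1)$ define semigroups $e^{-\sigma\mathsf D_i}$, $\sigma\ge0$. These are the delay in time, the translations in $y$, and $f\mapsto e^{-\sigma}f(e^{-\sigma}z)$. None of them increases the seminorms
$$
|f|_{l,k}=\sum_{|\alpha|\le l}\|\D_z^k\mathsf D^\alpha f\|_{L^2(z\,dt\,dy\,dz)},
$$
and $\|f\|_s$ is equivalent to $\sum_{k\le s}|f|_{5(s-k),k}$. Set
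$$
S'_\lambda=\prod_{i=0}^d\int_0^\infty\omega(\sigma)e^{-\sigma\lambda^{-1/5}\mathsf D_i}d\sigma,\qquad
S''_\lambda[\omega]f=\int_0^\infty\omega(\sigma)f\Big(z+\frac\sigma\lambda\Big)d\sigma .
$$
Integration by parts in $\sigma$ and Taylor's formula give, for $l\le l'$,
$$
|S'_\lambda f|_{l',k}\le C\lambda^{(l'-l)/5}|f|_{l,k},\qquad |f-S'_\lambda f|_{l,k}\le C\lambda^{(l-l')/5}|f|_{l',k}.
$$

For any kernel $\tilde\omega$ that is smooth on $[0,\infty)$ and rapidly decreasing with its derivatives, $S''_\lambda[\tilde\omega]$ is uniformly bounded on $L^2(z\,dz)$ and commutes with $\D_t,\D_y,\D_z$. It also satisfies
$$
[\Theta,S''_\lambda[\tilde\omega]]=S''_\lambda[(\sigma\tilde\omega)'].
$$
It is therefore uniformly bounded for each $|\cdot|_{l,k}$. Write $S''_\lambda=S''_\lambda[\omega]$. For $n\ge1$,
$$
\D_z^nS''_\lambda=(-\lambda)^nS''_\lambda[\omega^{(n)}],\qquad 1-S''_\lambda=\lambda^{-n}S''_\lambda[\omega_n]\D_z^n,
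$$
where $\omega_n(\tau)=-\int_\tau^\infty\frac{(\sigma-\tau)^{n-1}}{(n-1)!}\omega(\sigma)d\sigma$. Hence, for $k\le k'$,
$$
|S''_\lambda f|_{l,k'}\le C\lambda^{k'-k}|f|_{l,k},\qquad |f-S''_\lambda f|_{l,k}\le C\lambda^{k-k'}|f|_{l,k'} .
$$

The product $S'_\lambda S''_\lambda$ has the required properties. To bound $|S'_\lambda S''_\lambda f|_{5(s'-k'),k'}$, use the first inequality of each pair with $k=\min(k',s)$ and $l=5(s-k)$. For the error, write $1-S'_\lambda S''_\lambda=(1-S'_\lambda)+S'_\lambda(1-S''_\lambda)$.

Away from $\Gamma$, $\|\cdot\|_s$ is the $H^{5s}$ norm in $(t,x)$, and we use $S'_\lambda$ alone with $\mathsf D=(\D_t,\nabla)$. Let $(\chi_i)$ be the partition of unity of \S\ref{sectdomain}, and let $\tilde\chi_i$ be cutoffs of the same kind, equal to $1$ on the support of $\chi_i$. With $S_\lambda^{(i)}$ the local operators, set $S_\lambda f=\sum_i\tilde\chi_iS_\lambda^{(i)}(\chi_if)$. Then $f-S_\lambda f=\sum_i\tilde\chi_i(1-S^{(i)}_\lambda)(\chi_if)$, and the estimates follow by summing squares. To get \eqref{interp}, write $f=S_\lambda f+(f-S_\lambda f)$ and optimize in $\lambda$. \qed

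\subsection{Proof of Lemma \ref{nonlin}}

We call \emph{coefficient} any function
$$
c=F\big(x,(\D_{t,x}^\beta(\vp-x))_{|\beta|\le6}\big),
$$
where $F$ and its derivatives are bounded, uniformly in $x$ and $\mu$, when the other arguments are bounded and $|D\vp-I|\le\frac12$. Let $\Lambda\ge1$ satisfy $\|\psi\|_{s+r}\le\Lambda^{5s}$. Since $\|\psi\|_r\le1$, \eqref{interp} gives $\|\psi\|_{j+r}\le C\Lambda^{5j}$ for $j\le s$. Let $|W|\le5s$, $|\beta|\le6$ and $j=\lfloor|W|/5\rfloor$. By \eqref{embed} and $r=d+9$,
$$
\|W\D^\beta\psi\|_0+\|W\D^\beta\psi\|_{L^\infty}\le C\|\psi\|_{j+r}\le C\Lambda^{|W|}.
$$
The chain rule then shows that every coefficient satisfies
\begin{equation}\label{coef}
\|Wc\|_{L^\infty}\le C_s\Lambda^{|W|}\qquad\text{for }|W|\le5s .
\end{equation}

We have $\cF'(\vp)=\sum_{|\beta|\le4}c_\beta\D^\beta$, where the $c_\beta$ are coefficients involving at most four derivatives of $\vp$. Write $\cF(\vp)-\cF(\vp^a)=\int_0^1\cF'(\vp^a+\tau\psi)\psi\,d\tau$, and take $\Lambda^{5s}=\max(1,\|\psi\|_{s+r})$. Leibniz's rule bounds the norm $\|\cdot\|_s$ of this expression by $C_s\Lambda^{5s}$, which is the first estimate.

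For the other two, let $|W|\le5(s+2)$ and $|\beta|\le4$. By \eqref{embed}, $W\D^\beta\xi$ is bounded by $C\|\xi\|_{s+r}$ both in $L^\infty$ and for $\|\cdot\|_0$, and likewise for $\psi$. The estimates follow from Taylor's formula and Leibniz's rule. \qed

\section{Existence for the linearized equations}\label{sectexist}

This section proves Proposition \ref{tame}. By Lemma \ref{lemlin}, the equation $\cF'(\vp)\xi=G$ is \eqref{strong} with $\xi=D\vp\,w$ and $f=D\vp^TG$. Injectivity follows from Proposition \ref{energy}. We construct a weak solution and then estimate its conormal and normal derivatives. We write $\theta=\theta_w$.

\subsection{Weak solutions}

Differentiate \eqref{weak} $j$ times in $t$. Then $\D_t^jw$ solves a problem of the same form. The commutators add to the right-hand side of \eqref{EE} at most $C_j\int_0^t\sum_{l\le j}\cE(\D_t^lw)^2$. By Gronwall's lemma,
\begin{equation}\label{timeder}
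\sup_{[0,T]}\cE(\D_t^jw)^2\le C_j(\vp)\sum_{l\le j}\int_0^T\big(\|\D_t^l\bff\|^2_{L^2_1}+\|\D_t^{l+1}g\|^2_{L^2}\big)dt .
\end{equation}
If $\VV$ is replaced by a finite dimensional subspace, \eqref{weak} becomes a linear differential system with a positive definite mass matrix. Its solution with zero Cauchy data vanishes to infinite order at $t=0$ and satisfies \eqref{timeder}. Since $\VV$ is separable, Galerkin's method gives a solution $w\in C^\infty_\flat(\VV)$ of \eqref{weak}. By \eqref{timeder} it is unique and depends continuously on $(\bff,g)\in C^\infty_\flat(L^2_1\times L^2)$.

\subsection{Conormal regularity}\label{sectconormal}

Let $Z$ be one of $Z_1,\dots,Z_d$. Its flow $\gamma_\sigma$ preserves $\overline\Omega$, and $h_0\circ\gamma_\sigma/h_0$ belongs to $C^\infty_b$ together with its inverse. With $j_\sigma=\det D\gamma_\sigma$, define $U_\sigma w$ by
$$
h_0\,U_\sigma w=j_\sigma(D\gamma_\sigma)^{-1}\,(h_0w)\circ\gamma_\sigma .
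$$
Piola's identity gives $\theta_{U_\sigma w}=j_\sigma\,\theta_w\circ\gamma_\sigma$. So $(U_\sigma)$ is a strongly continuous group on $\VV$. Its generator $\cL$ satisfies
\begin{equation}\label{lie}
\cL w=Zw+mw,\qquad \theta_{\cL w}=Z\theta_w+(\dv Z)\theta_w ,
\end{equation}
with a matrix $m\in C_b^\infty(\overline\Omega)$.

Change variables by $\gamma_\sigma$ in \eqref{weak}, and take $U_\sigma v$ as the new test function. We find that $U_\sigma w$ solves \eqref{weak} with
$$
A_i^\sigma=m_\sigma(A_i\circ\gamma_\sigma)m'_\sigma,\quad a^\sigma=j_\sigma^{-1}a\circ\gamma_\sigma,\quad
\bff^\sigma=m_\sigma\,\bff\circ\gamma_\sigma,\quad g^\sigma=g\circ\gamma_\sigma .
$$
The matrices $m_\sigma,m'_\sigma\in C_b^\infty(\overline\Omega)$ depend smoothly on $\sigma$, do not depend on $t$, $\mu$ or $\vp$, and equal $I$ at $\sigma=0$. Let $\bw^\sigma=(U_\sigma w,\sqrt\mu\,\theta_{U_\sigma w})$. Then $(U_\sigma w-w)/\sigma$ solves \eqref{weak} with the original $\cA$ and $a$ and with the sources
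$$
\frac{\bff^\sigma-\bff}\sigma-\frac{\cA^\sigma-\cA}\sigma\,\bw^\sigma,\qquad
\frac{g^\sigma-g}\sigma-\frac{a^\sigma-a}\sigma\,\theta_{U_\sigma w}.
$$
If $(Z\bff,Zg)\in C^\infty_\flat(L^2_1\times L^2)$, these sources converge in that space as $\sigma\to0$. Hence $\cL w\in C^\infty_\flat(\VV)$, and $\cL w$ solves \eqref{weak} with the limiting sources.

Now take $\bff=(f,0)$ and $g=0$, and iterate. Let $\cL^I$ be a product of $n$ operators chosen among these generators and $\D_t$. By induction on $n$, $\cL^Iw$ belongs to $C^\infty_\flat(\VV)$ and solves \eqref{weak} with sources $\bff_I$ and $g_I$. Up to fixed factors in $C^\infty_b(\overline\Omega)$, these are sums of terms
\begin{equation}\label{sources}
Wf\ \text{ and }\ (W_1A_i)\,W_2\D_t^i\bw\quad\text{for }\bff_I,\qquad (W_1a)\,W_2\theta\quad\text{for }g_I,
\end{equation}
where the words are conormal, $|W|\le n$, $|W_1|+|W_2|\le n$ and $|W_2|\le n-1$. The last inequality and \eqref{lie} show that these sources admit one more conormal derivative, so the induction continues. In particular $w$ is smooth in $[0,T]\times\Omega$.

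\subsection{Conormal estimates}

Fix $s$, normalize $\|G\|_2=1$, and choose $\Lambda\ge1$ with
$$
\Lambda^{5s}=\max\big(1,\|\psi\|_{s+r},\|G\|_{s+2}\big).
$$
We must show that $\|\xi\|_s\le C_s\Lambda^{5s}$. For a function $u$ that is smooth in $[0,T]\times\Omega$, write $u\in O_k(l)$ if
$$
\|Wu\|_0\le C_s\Lambda^{l+|W|}
$$
for all words $W$ with at most $k$ letters $\D_j$ and with $l+|W|\le5s$. The definition and \eqref{coef} give four rules.
\begin{itemize}
\item $O_k(l)\subset O_k(l+1)$.
\item Multiplication by a coefficient preserves $O_k(l)$.
\item A conormal derivative maps $O_k(l)$ into $O_k(l+1)$.
\item If $u\in O_k(0)$ and $\nabla u\in O_k(5)$, then $u\in O_{k+1}(0)$.
\end{itemize}
By \eqref{interp}, $\|G\|_{j+2}\le C\Lambda^{5j}$ for $j\le s$. Hence $f$ and $\nabla f$ belong to $O_s(0)$. It is enough to prove that $w\in O_s(0)$.

\begin{lem}\label{lemco}
One has $w,\theta\in O_0(0)$.
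\end{lem}

\begin{proof}
Let $e_n(t)$ be the sum of the $\cE(\cL^Iw)(t)$ over the products of at most $n$ operators. By \eqref{lie}, it controls $W\bw$ and $W\dot\bw$ in $L^2_1$, and $W\theta$ in $L^2$, for conormal words with $|W|\le n$.

The first derivatives of $A_i$ and $a$ are coefficients. So in \eqref{sources}, for $n\le5s$,
$$
|W_1A_i|+|W_1a|\le C\Lambda^{\max(|W_1|-1,0)}\le C\Lambda^{n-|W_2|-1},\qquad |\D_tW_1a|\le C\Lambda^{n-|W_2|}.
$$
The factors $W_2\D_t^i\bw$ and $W_2\dot\theta$ are controlled by $e_{|W_2|+1}$, and $W_2\theta$ by $e_{|W_2|}$. Proposition \ref{energy} thus gives
$$
e_n(t)^2\le C\Lambda^{2n}+C\sum_{l\le n}\Lambda^{2(n-l)}\int_0^te_l^2\,dt' .
$$
Apply Gronwall's lemma to $\sum_{n\le5s}\Lambda^{-2n}e_n^2$.
\end{proof}

\subsection{Normal regularity}

\begin{lem}\label{lemno}
If $k<s$ and $w,\theta\in O_k(0)$, then $w,\theta\in O_{k+1}(0)$.
\end{lem}

\begin{proof}
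{\bf Step 1: the divergence.} We have $R,\rho\in O_k(2)$. Since $h_0\nabla$ is conormal, \eqref{strong} gives
$$
a\nabla\theta=R-f-\theta\nabla a-\sqrt\mu\,(\rho\nabla h_0+h_0\nabla\rho)\in O_k(3).
$$
As $a\ge c$, the function $1/a$ satisfies \eqref{coef}, and $\nabla\theta\in O_k(3)$.

\smallskip
{\bf Step 2: the normal component.} Let $w_\perp=w\cdot\nabla h_0$. In a boundary chart,
$$
\theta=\D_z(zw_\perp)+z\,m,
$$
where $m$ is a combination of the components of $w$ and $\D_yw$, so that $m\in O_k(1)$. The function $\tilde\theta=\theta-zm$ is square integrable, and
$$
\D_z\tilde\theta=\D_z\theta-(\Theta+1)m\in O_k(3).
$$
For almost every $(t,y)$ we have $zw_\perp=\int_0^z\tilde\theta$. Indeed, the constant of integration vanishes because $1/z\notin L^2(z\,dz)$ near $0$. So $w_\perp(z)=\int_0^1\tilde\theta(\sigma z)d\sigma$. If $W$ is a product of $\D_t,\D_y,\Theta$ and $j\le k$, then
$$
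W\D_z^{j+1}w_\perp(z)=\int_0^1\sigma^{j+1}\big(W\D_z^{j+1}\tilde\theta\big)(\sigma z)\,d\sigma .
$$
The dilation by $\sigma\le1$ has norm at most $1/\sigma$ on $L^2(z\,dz)$. Hence $\D_zw_\perp\in O_k(3)$, after summing squares over the charts. The derivatives $\D_y$ are conormal, and so are all derivatives away from $\Gamma$. We conclude that
\begin{equation}\label{normalpart}
\nabla h_0\cdot\D_iw\in O_k(3)\qquad(1\le i\le d).
\end{equation}

\smallskip
{\bf Step 3: the tangential components.} Let $\Pi$ be the matrix with entries $\Pi_{lj}=\delta_{lj}-(\D_lh_0)\nu_j$, so that $Z_l=\sum_j\Pi_{lj}\D_j$. By \eqref{strong}, $R-f$ is a gradient. Therefore
$$
\big(\Pi\,\D_i(R-f)\big)_l=Z_l(R-f)_i\in O_k(3).
$$
Let $u=\D_iw$, and let $\mathsf M_j$ be the upper left $d\times d$ block of $A_j$. Expand $\D_iR$. The terms in which $\D_i$ falls on some $A_j$ are in $O_k(2)$. The terms containing $\D_t^j\D_i\theta$, $j\le2$, are in $O_k(5)$ by Step 1. Together with \eqref{normalpart}, this gives
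$$
\Pi(\mathsf M_2\ddot u+\mathsf M_1\dot u+\mathsf M_0u)\in O_k(5),\qquad \nabla h_0\cdot\ddot u\in O_k(5).
$$
Define a matrix $\mathsf M$ by $\mathsf M\zeta=\Pi\mathsf M_2\zeta+(\nabla h_0\cdot\zeta)\mathsf M_2\nu$. Since $\mathsf M_2$ is symmetric,
$$
\zeta\cdot\mathsf M\zeta=\zeta\cdot\mathsf M_2\zeta\ge c|\zeta|^2 .
$$
So $\mathsf M^{-1}$ satisfies \eqref{coef}, and $u$ solves an ordinary differential equation
$$
\ddot u=c_1\dot u+c_0u+F,\qquad F\in O_k(5),
$$
where $c_0,c_1$ satisfy \eqref{coef} and $u$ vanishes to infinite order at $t=0$. Apply a word $W$ with at most $k$ letters $\D_j$ and $|W|+5\le5s$. The commutators involve only shorter subwords of $W$ acting on $u$ and $\dot u$. Use Gronwall's lemma at each $x\in\Omega$ and integrate in $x$. By induction on the length of $W$, we get $u,\dot u\in O_k(5)$.

We have shown that $\nabla w,\nabla\theta\in O_k(5)$, and the fourth rule concludes.
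\end{proof}

The two lemmas give $w\in O_s(0)$. Hence $\xi=D\vp\,w\in O_s(0)$ and $\|\xi\|_s\le C_s\Lambda^{5s}$. Since $s$ is arbitrary, \eqref{hardy} shows that $\xi\in\EE_T$. Proposition \ref{tame} is proved. \qed

\section{The initial conditions}\label{sectinit}

\subsection{Invertibility of $\mathbf d$}

By \eqref{Lag}, the operator in \eqref{recur} is
$$
\mathbf dw=w+Q_w\nabla B+h_0\nabla P_w+2P_w\nabla h_0,
$$
with $P_w=\mu(\frac12\nabla B\cdot w-\frac13h_0\dv w)$ and $Q_w=\frac32P_w+\frac\mu4\nabla B\cdot w$. Set
\begin{gather*}
\bl p=h_0\nabla p+\big(2\nabla h_0+\tfrac32\nabla B\big)p,\qquad \bl^*w=-h_0\dv w+\tfrac32\nabla B\cdot w,\\
\mathsf G=\big(I+\tfrac\mu4\nabla B\otimes\nabla B\big)^{-1}.
\end{gather*}
The operators $\bl$ and $\bl^*$ are formally adjoint in $L^2_1$, and
\begin{equation}\label{defd}
\mathbf d=\mathsf G^{-1}+\frac\mu3\,\bl\,\bl^* .
\end{equation}
Thus $(\mathbf dw,w)_{L^2_1}\ge\|w\|_{L^2_1}^2$ for $w\in H^2(\Omega)$. This is the injectivity used in Section \ref{sectmain}.

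\begin{prop}\label{elliptic}
For each $k$ there is $k''$, depending only on $k$ and $d$, with the following property. If $\sqrt\mu|\nabla h_0|\le1/(k+1)$ on $\Gamma$, then for $f\in H^{k''}(\Omega)$ the equation $\mathbf dw=f$ has a solution with $\|w\|_{H^k}\le C\|f\|_{H^{k''}}$.
\end{prop}

\begin{proof}
We may assume $\mu>0$. It suffices to solve the scalar equation
\begin{equation}\label{scalar}
p+\frac\mu3\bl^*\mathsf G\bl p=g,\qquad g:=\frac\mu3\bl^*\mathsf Gf,
\end{equation}
and to set $w=\mathsf G(f-\bl p)$. Indeed $\frac\mu3\bl^*w=p$ then holds, so that $\mathbf dw=f$.

\smallskip
{\bf Step 1: conormal regularity.} Let $\mathbf p=(p,\sqrt\mu\,h_0\nabla p)$. The quadratic form
$$
\|p\|_{L^2_1}^2+\frac\mu3(\mathsf G\bl p,\bl p)_{L^2_1}
$$
equals $(\mathsf A\mathbf p,\mathbf p)_{L^2_1}$, with a matrix $\mathsf A$ bounded in $C_b^\infty$ and positive definite uniformly in $\mu$. The Lax--Milgram theorem on $\{p:\mathbf p\in L^2_1\}$ gives a solution of \eqref{scalar}. Composition with a flow $\gamma_\sigma$ preserves this space and changes $\mathbf p$ into $\mathbf p\circ\gamma_\sigma$ times a smooth invertible matrix independent of $\mu$. Taking difference quotients as in \S\ref{sectconormal}, we get $\|Wp\|_{L^2_1}\le C\|g\|_{H^{|W|}}$ for all conormal words $W$.

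\smallskip
{\bf Step 2: the equation in a boundary chart.} Let $\mathsf n$, $\mathsf c$ and $\mathsf G_0$ be the values at $z=0$ of $\nabla h_0$, $\nabla h_0+\frac32\nabla B$ and $\mathsf G$. Up to $z$ times first order conormal operators,
$$
\bl=\mathsf c+\mathsf n(\Theta+1),\qquad \bl^*=\big(\mathsf c-\mathsf n(\Theta+1)\big)\cdot{}.
$$
Let $\chi$ be the cutoff attached to the chart, and let $\tilde p=\chi p$. Since $\Theta\chi$ is divisible by $z$, \eqref{scalar} gives
\begin{equation}\label{model}
\tilde p-\gamma(y)(\Theta+1)^2\tilde p=c\,g+z\,\mathcal Qp,\qquad
\gamma=\frac{\mu\,\mathsf n\cdot\mathsf G_0\mathsf n}{3+\mu\,\mathsf c\cdot\mathsf G_0\mathsf c}.
\end{equation}
Here $\mathcal Q$ has order two in $(\D_y,\Theta)$. Its coefficients and $c$ are supported in the chart and smooth uniformly in $\mu$. By hypothesis, $0\le\gamma(k+1)^2\le\frac13$.

\smallskip
{\bf Step 3: normal regularity.} We claim that for $j\le k+1$, each conormal derivative of $\nabla^jp$ is bounded in $L^2_1$ by a Sobolev norm of $g$, whose order depends only on the number of derivatives taken. The case $j=0$ is Step 1. Let $j\ge1$ and $v=\D_y^\alpha\Theta^l\D_z^j\tilde p$. Since $\D_z^j\Theta=(\Theta+j)\D_z^j$ and $\D_z^j(z\,\cdot)=(\Theta+j)\D_z^{j-1}$, \eqref{model} yields
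$$
v-\gamma(\Theta+1+j)^2v=F.
$$
The function $F$ consists of derivatives of $g$, of conormal derivatives of $\D_z^{j'}p$ with $j'<j$, and of terms $\D_y^{\alpha'}\Theta^{l'}\D_z^j\tilde p$ with $|\alpha'|<|\alpha|$ and $l'\le l+2$. By induction on $j$ and then on $|\alpha|$, it is bounded in $L^2(z\,dy\,dz)$.

For $\tau>0$, let $v_\tau=zv/(z+\tau)$ and $j_\tau=j-\tau/(z+\tau)\in[0,j]$. The function $zv$ is a combination of conormal derivatives of $\D_z^{j-1}\tilde p$. So $v_\tau$, $\Theta v_\tau$ and $\Theta^2v_\tau$ lie in $L^2(z\,dy\,dz)$, and
$$
v_\tau-\gamma(\Theta+1+j_\tau)^2v_\tau=\frac z{z+\tau}F .
$$
The operator $\Theta+1$ is skew-adjoint on this space. Taking the scalar product with $v_\tau$,
$$
\|v_\tau\|^2+\|\sqrt\gamma\,(\Theta+1)v_\tau\|^2-\|\sqrt\gamma\,j_\tau v_\tau\|^2\le\|F\|\,\|v_\tau\| .
$$
Hence $\|v_\tau\|\le\frac32\|F\|$, and the claim follows as $\tau\to0$.

Since $\bl$ is conormal, the derivatives of $w$ of order at most $k+1$ are bounded in $L^2_1$. We conclude with \eqref{hardy}.
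\end{proof}

\subsection{Proof of Theorem \ref{small}}

Let $k'$ be given by Proposition \ref{stab}, and let $N=\max(N(k'),3k')$. For $l>d/2$, the operators $F_j$ in \eqref{recur} are bounded and Lipschitz from bounded sets of $H^{l+2}$ into $H^l$, uniformly in $\mu$. This uses $\nabla(h_0+B)\in H^\infty$.

Set $l_N=N$, and for $j=N-1,\dots,1$ set $l_j=\max(l_{j+1},l_{j+1}'')+2$, with the notation of Proposition \ref{elliptic}. Take $n=l_1$ and $\eps=1/(n+1)$. That proposition determines successively $\vp_j\in H^{l_j}$ for $2\le j\le N$. So the data are compatible at order $N$, and $\mathfrak m_N\le C(\|u_0\|_{H^n})$.

On $\Gamma$ we have
$$
\tfrac34\le1-\tfrac\mu4|\nabla h_0|^2\le1+\mu\nabla B\cdot\nabla(h_0+B)\le C,
$$
so \eqref{taylor} gives $\mathfrak a\ge\delta/C$. Theorem \ref{main} provides $\vp^\mu$ and $\vp^0$ on a common interval $[0,T]$, with uniform bounds in $x+\XX^{k'}_T$.

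Finally, $\cF$ is affine in $\mu$, and $\mathbf d=I$ for $\mu=0$. Thus \eqref{recur} gives
$$
\vp^\mu_{j+2}=-F_j|_{\mu=0}(\vp^\mu_1,\dots,\vp^\mu_{j+1})+O(\mu)\quad\text{in }H^{N-2}.
$$
By induction, $\vp_j^\mu-\vp_j^0=O(\mu)$ in $H^{N-2j}$ for $j\le k'$. Proposition \ref{stab} applies with $\Delta\le C\mu$. \qed

\section{Large contact angles}\label{sectlarge}

We prove Theorem \ref{large} by testing the equation against a singular solution of the homogeneous elliptic problem. Define $\kappa>0$ by
$$
\kappa(\kappa+2)=\frac3{\mu\alpha^2}.
$$
The hypothesis $\mu\alpha^2>12/5$ means that $\kappa<\frac12$. In both cases (a) and (b), $|\nabla h_0|=\alpha$ on $\Gamma$, and the Laplacian $\Delta h_0$ is negative in $\Omega$.

\subsection{A singular test function}

\begin{lem}
There is a smooth function $\Psi>0$ on $\Omega$ such that
\begin{equation}\label{Psi}
\frac\mu3h_0^3\dv\big(h_0^{-1}\nabla\Psi\big)=\Psi,\qquad |\nabla^j\Psi|\le Ch_0^{-\kappa-j}\quad(j\le2).
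\end{equation}
In case (b), $\Psi$ and its derivatives decay exponentially at infinity.
\end{lem}

\begin{proof}
In case (a), take the radial solution that is regular at the origin, with $\Psi(0)=1$. With $\varrho=|x|$, it satisfies
$$
\big(\varrho^{d-1}h_0^{-1}\Psi'\big)'=\frac3\mu\varrho^{d-1}h_0^{-3}\Psi,
$$
so it is increasing and positive. In case (b), take the exponentially decaying solution that is positive at infinity. The inequalities $\Psi>0$ and $\Psi'<0$ propagate to the left.

In both cases the shoreline is a regular singular point of an equation with analytic coefficients. The indicial equation is $\sigma(\sigma-2)=3/(\mu\alpha^2)$, with roots $-\kappa$ and $2+\kappa$. The bounds follow from Frobenius' theorem.
\end{proof}

\subsection{Proof of Theorem \ref{large}}

Suppose that such a solution exists. Let $u=\dot\vp$ and
$$
m(t,x)=\sup_{t'\le t}|Du(t',x)| .
$$
Then $m$ is bounded, and $m(t,x)\to0$ as $t\to0$ for each $x\in\Omega$. Let $\mathsf C=J^{-1}D\vp^{-T}$. By Piola's identity, \eqref{Lag} reads
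$$
h_0\dot u+\dv\Big(h_0^2\big(\tfrac12+\tfrac\mu3\ddot h\big)\mathsf C\Big)=0,
$$
the divergence being taken row by row. For small $t$ we have $\mathsf C=I+O(t)$ and $\dot{\mathsf C}=O(1)$, and
$$
\dot h=-h_0\,\mathsf C:Du=-h_0\dv u+O(th_0m).
$$
Integrate the equation in time, using $\int_0^t\ddot h\,\mathsf C=\dot h\,\mathsf C-\int_0^t\dot h\,\dot{\mathsf C}$. We obtain
\begin{equation}\label{integrated}
h_0u+\dv\Big(h_0^2\Big[\big(\tfrac t2-\tfrac\mu3h_0\dv u\big)I+\mathsf E\Big]\Big)=0,\qquad |\mathsf E|\le C(t^2+th_0m).
\end{equation}

Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$
\Psi_t=\chi(h_0/t^2)\Psi,\qquad v=h_0^{-1}\nabla\Psi_t .
$$
Multiply \eqref{integrated} by $v$ and integrate by parts. There is no boundary term. Indeed $v$ vanishes near $\Gamma$, and in case (b) it decays exponentially while $u$ grows at most linearly. Since $\frac12\int h_0^2\dv v=\int\Psi_t\Delta h_0$, we get
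$$
-t\int_\Omega\Psi_t\,\Delta h_0=\int_\Omega\Big(\Psi_t-\frac\mu3h_0^3\dv v\Big)\dv u+\int_\Omega h_0^2\,\mathsf E:Dv .
$$

By \eqref{Psi}, the first integrand on the right is supported in $\{t^2\le h_0\le2t^2\}$ and is $O(t^{-2\kappa})$. Its integral is $O(t^{2-2\kappa})$.

For the second, $Dv$ vanishes where $h_0\le t^2$, and $|Dv|\le Ch_0^{-3-\kappa}e^{-c|x|}$ for some $c>0$. This integral is therefore bounded by
$$
Ct^2\int_{h_0\ge t^2}h_0^{-1-\kappa}e^{-c|x|}dx+Ct\int_\Omega m\,h_0^{-\kappa}e^{-c|x|}dx=O(t^{2-2\kappa})+o(t),
$$
where we used dominated convergence in the last term.

Divide by $t$ and let $t\to0$. Since $\kappa<\frac12$, the right-hand side tends to $0$. The left-hand side tends to $-\int_\Omega\Psi\,\Delta h_0>0$. This contradiction proves the theorem. \qed

\end{document}
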